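\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[T1]{fontenc}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Fh}{\hat{\mathcal{F}}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\z}{\mathbf{z}}
\newcommand{\X}{\mathbf{X}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}{Assumption}[section]
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\title{Optimal control of branching diffusion processes:\\ regularization by demographic noise}
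\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the control of a population of $N$ branching diffusions whose size is kept constant. We work in the regime where the randomness of births and deaths survives as $N\to\infty$, so that the population becomes a Fleming--Viot process. The cost is a general function of the empirical measure. We prove that this demographic noise, however weak, prevents the formation of shocks: in any dimension and on any time interval, the solution of the associated Pontryagin system is Lipschitz uniformly in $N$. No product structure, convexity, monotonicity or smallness is assumed. It follows that the limiting value function has a Lipschitz gradient on the whole Wasserstein space, and that the optimal control is Markov and unique in law. The corresponding mean field game has at most one equilibrium in law, and exactly one if the costs are convex in the individual state. These conclusions are false without the noise. The main difficulty is that the control is a critical perturbation of the noise. We overcome it by an entropy estimate along ancestral lines.
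\end{abstract}

\noindent{\bf Keywords.} Stochastic control, branching diffusion process, Fleming--Viot process, mean field game, regularization by noise.

\medskip
\noindent{\bf MSC 2020.} Primary 93E20, 60J68, 49N80; secondary 60J80, 60H50.

\section{Introduction}

Dynamic programming solves a stochastic control problem in two stages. One first characterizes the value function by a Hamilton--Jacobi--Bellman (HJB) equation. One then reads the optimal control from its gradient. The first stage can be carried out with viscosity solutions, but the second requires regularity. When the state is a large population, regularity is the exception: unless the cost is convex, the gradient develops shocks and optimal controls are not unique. Mean field games suffer from the same defect outside the monotone setting. In this paper, we show that the defect disappears for branching populations, as soon as the randomness of reproduction is retained in the limit.

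The control of branching diffusions goes back to \"Ust\"unel~\cite{ustunel} and Nisio~\cite{nisio}. Claisse~\cite{claisse} treated costs which are products over the particles. This form reduces the problem to an HJB equation on $\R^d$, from which an optimal Markov control is obtained when the solution is smooth. For general costs and finitely many particles, a viscosity characterization was given by Ocello~\cite{ocello26}. Two large population limits have been considered. In the first one, the fluctuations average out. This leads to the mean field games of Claisse, Ren and Tan~\cite{crt} and to the McKean--Vlasov problems of~\cite{cklt,ehlt}. In the second one, reproduction is accelerated and the limit is a superprocess. There Ocello~\cite{ocello23} proved a verification theorem, and constructed the smooth solution that it requires for exponential costs, which again have a product structure.

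A related line of research asks whether noise can force uniqueness in mean field problems. Without noise, the value function of a non-convex problem is smooth on an open dense set~\cite{cs}, but not everywhere. Uniqueness was restored by a common noise for linear-quadratic games in~\cite{foguen}, and in~\cite{delarue19} by an infinite dimensional noise which does not preserve the mean field structure. Delarue and Ouknine~\cite{do} preserved this structure with the rearranged heat equation, for one-dimensional players without idiosyncratic noise. See also~\cite{dms} for HJB equations driven by a diffusion on purely atomic measures. The closest work to ours is that of Bayraktar, Cecchin, Cohen and Delarue~\cite{bccd}. They use the noise of population genetics on a finite state space, together with an additional drift which repels the population strongly enough from the boundary of the simplex.

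Here we consider this noise on $\R^d$, where it is generated by the births and deaths of the controlled particles themselves. No forcing is added, and the initial distribution may be singular. Our main result is a Lipschitz estimate, uniform in the number of particles, for a general forward--backward system posed on the genealogical tree. It applies both to optimal control with a general cost and to games which are neither monotone nor potential.

The difficulty can be seen on the genealogy. The population at time $\tau$ has about $2/(\gamma(\tau-r))$ ancestors at time $r$, where $\gamma$ is the intensity of the noise. Removing a bounded drift from all ancestral lines by Girsanov's theorem therefore costs an entropy of order $\gamma^{-1}\int^\tau dr/(\tau-r)$. This diverges, and each dyadic time scale contributes the same amount. The control is thus a critical perturbation of the noise, and a large one when $\gamma$ is small. Our key observation is that one only has to pay for the \emph{oscillation} of the drift along the lines. At equilibrium, the drift is a function of a bounded semimartingale, so that these oscillations are summable over the scales.

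The rest of the method combines known ideas in this new setting. We use Kingman's coalescent~\cite{kingman}, a distinguished line of descent as in~\cite{lpp,dk}, and Bismut's integration by parts~\cite{bismut}. Locating a scale with small energy and deducing regularity from it is a classical scheme for parabolic systems~\cite{struwe,xz}. Solving a forward--backward system through an a priori gradient bound is the strategy of~\cite{delarue02}. In the passage to the limit, we use compactness of the finite dimensional solutions, as in~\cite{jm}, and integrate them against product measures, as in~\cite{cdjs}.

Section~\ref{sec:form} describes the model and states the results. Section~\ref{sec:prop} gathers the properties of the genealogy that we need. The uniform estimate is proved in Section~\ref{sec:est}, and we pass to the limit in Section~\ref{sec:lim}. Section~\ref{sec:app} deals with the control problem and the game.

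\section{Formulation of the problem}\label{sec:form}

\subsection{Controlled branching diffusions}

Fix $T>0$, $\gamma>0$ and integers $d,q\geq1$. Let $\Pc_p$ be the set of probability measures on $\R^d$ with a finite moment of order $p$. We endow $\Pc_1$ with the Wasserstein distance $W_1$. For $N\geq2$ and $\x=(x_1,\dots,x_N)\in(\R^d)^N$, we set
\[
m_\x:=\frac1N\sum_k\delta_{x_k},\qquad |\x|_\infty:=\max_k|x_k|,\qquad |\x|_1:=\frac1N\sum_k|x_k|.
\]
We write $\x^{kj}$ for the configuration obtained by replacing $x_j$ by $x_k$. The derivative in $x_k$ is denoted by $D_k$, the derivative in the direction $\z$ by $D_\z=\sum_kz_k\cdot D_k$, and the Laplacian in all the variables by $\Delta$.

Let $(B^j)$ be Brownian motions in $\R^d$ and $(Q^{kj})_{k\neq j}$ Poisson processes of rate $\gamma/2$, all independent, with natural filtration $(\Fc_s)$. A control is a bounded progressive process $\alpha=(\alpha^1,\dots,\alpha^N)$. The population starting from $\x$ at time $t$ is given by
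\begin{equation}\label{eq:sde}
dX^j_s=\alpha^j_s\,ds+dB^j_s+\sum_{k\neq j}\big(X^k_{s-}-X^j_{s-}\big)\,dQ^{kj}_s,\qquad \X_t=\x.
\end{equation}
Thus each particle gives birth at rate $\gamma(N-1)/2$, and its child takes the label of another particle, which dies. This is the Moran model. We shall use the operators
\begin{align*}
\Rc\phi(\x)&:=\frac\gamma2\sum_{k\neq j}\big(\phi(\x^{kj})-\phi(\x)\big),\\
\Rc^i\phi(\x)&:=\frac\gamma2\sum_{k\neq j}\big(\1_{j\neq i}+\1_{k=i}\big)\big(\phi(\x^{kj})-\phi(\x)\big),
\end{align*}
which make sense for any number of particles. Under $\Rc^i$, the particle $i$ never dies and reproduces twice as fast. We show in Lemma~\ref{lem:ito} that this describes the population seen from the ancestral line of a typical individual. The limit of this pair as $N\to\infty$ is our state process. For a function $\phi$ on $(\R^d)^n$, denote
\[
\langle\phi\rangle(x,\mu):=\int\phi(x,x_2,\dots,x_n)\,\mu(dx_2)\cdots\mu(dx_n).
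\]

\begin{definition}\label{def:pop}
A \emph{controlled population} starting from $(t,\mu)\in[0,T]\times\Pc_2$ consists of a probability space with a filtration $(\Fc_s)$ satisfying the usual conditions, a continuous adapted process $(\xi,m)$ in $\R^d\times\Pc_1$ with $m_t=\mu$, and a progressive process $\alpha$ with $\E\int_t^T|\alpha_s|^2ds<\infty$. We require that, for some subfiltration $(\Gc_s)$ to which $m$ is adapted and some $(\Gc_s)$-progressive random field $\beta_s(x)$:

\smallskip\noindent{\rm(i)} $m_s$ is the conditional law of $\xi_s$ given $\Gc_s$ for all $s$, and $\beta_s(\xi_s)=\E[\alpha_s\mid\Gc_s\vee\sigma(\xi_s)]$ for almost all $s$;

\smallskip\noindent{\rm(ii)} for all $n\geq1$ and $\phi\in C^{1,2}_b([t,T]\times(\R^d)^n)$, the following process is a martingale:
\[
\langle\phi_s\rangle(\xi_s,m_s)-\int_t^s\Big\langle\Big(\partial_r+\tfrac12\Delta+\Rc^1+\alpha_r\cdot D_1+\sum_{k=2}^n\beta_r(x_k)\cdot D_k\Big)\phi_r\Big\rangle(\xi_r,m_r)\,dr.
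\]
\end{definition}

Taking $n=1$, we see that $\xi_s-\xi_t-\int_t^s\alpha_rdr$ is a Brownian motion. Taking $n=1,2$ and conditioning on $\Gc_s$, we see that for $\varphi\in C^2_b$,
\[
m_s(\varphi)-\int_t^sm_r\big(\tfrac12\Delta\varphi+\beta_r\cdot D\varphi\big)dr
\]
is a $(\Gc_s)$-martingale with bracket $\gamma\int_t^s(m_r(\varphi^2)-m_r(\varphi)^2)dr$. Hence $m$ is a Fleming--Viot process~\cite{fv} with drift $\beta$.

\subsection{Three finite horizon problems}

\paragraph{Optimal control.} Let $f,g:\Pc_1\to\R$ be bounded and continuous. Suppose that they have Lions derivatives $F=D_\mu f$ and $G=D_\mu g$ (see~\cite{cd}), so that $ND_i[f(m_\x)]=F(x_i,m_\x)$. The value functions are
\begin{align*}
v_N(t,\x)&:=\inf\E\Big[g(m_{\X_T})+\int_t^T\Big(\frac1{2N}\sum_k|\alpha^k_s|^2+f(m_{\X_s})\Big)ds\Big],\\
v(t,\mu)&:=\inf\E\Big[g(m_T)+\int_t^T\Big(\frac12|\alpha_s|^2+f(m_s)\Big)ds\Big].
\end{align*}
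The first infimum is over controls in~\eqref{eq:sde}, and the second over controlled populations.

\paragraph{Mean field game.} Let now $f,g:\R^d\times\Pc_1\to\R$ be continuous, with $f(0,\cdot)$ and $g(0,\cdot)$ bounded, and set $F=D_xf$ and $G=D_xg$. An agent takes the flow $m$ as given and, as in~\cite{crt}, pays the costs of all its descendants. By~\eqref{eq:many} below, this amounts to paying the cost along $\xi$. We thus call a controlled population an \emph{equilibrium} if $\theta=0$ minimizes
\begin{equation}\label{eq:game}
\E\Big[g(\xi^\theta_T,m_T)+\int_t^T\Big(\frac12|\alpha_s+\theta_s|^2+f(\xi^\theta_s,m_s)\Big)ds\Big],\qquad \xi^\theta_s:=\xi_s+\int_t^s\theta_r\,dr,
\end{equation}
among bounded progressive processes $\theta$.

\paragraph{Forward--backward system.} Both problems lead to a system of the following type, with $q=d$ and $b(x,y)=-y$. We may truncate this $b$, since $Y$ below is bounded a priori.

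\begin{assumption}\label{hyp}
The maps $b:\R^d\times\R^q\to\R^d$, $F:\R^d\times\Pc_1\times\R^q\to\R^q$ and $G:\R^d\times\Pc_1\to\R^q$ are bounded by $K$ and $K$-Lipschitz in each argument.
\end{assumption}

A solution is a controlled population together with a progressive process $Y$ such that
\begin{equation}\label{eq:fb}
\alpha_s=b(\xi_s,Y_s),\qquad Y_s=\E\Big[G(\xi_T,m_T)+\int_s^TF(\xi_r,m_r,Y_r)\,dr\,\Big|\,\Fc_s\Big].
\end{equation}
Identities involving $\alpha$ are understood $ds\otimes d\P$-almost everywhere.

We also need the version of~\eqref{eq:fb} with $N$ particles. A family of functions $(\Phi^i)_{i\leq N}$ is called \emph{symmetric} if $\Phi^i(\x)$ is a function of $(x_i,m_\x)$ which does not depend on $i$. We say that $(b_N,F_N,G_N)$ are \emph{admissible data} if these maps are of class $C^\infty_b$ and bounded by $K$, if $b_N$ is $K$-Lipschitz in each argument, if $F_N=(F_N^i)$ and $G_N=(G_N^i)$ are symmetric, and if
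\[
|F^i_N(\x,y)-F^i_N(\x',y')|\leq K\big(|x_i-x_i'|+|\x-\x'|_1+|y-y'|\big),
\]
and likewise for $G_N$. Mollifying $b$, $F(x_i,m_\x,y)$ and $G(x_i,m_\x)$ by a product kernel gives admissible data which are uniformly as close to them as we wish. Consider
\begin{equation}\label{eq:pde}
\partial_tU^i+\frac12\Delta U^i+\Rc^iU^i+\sum_kb_N(x_k,U^k)\cdot D_kU^i+F^i_N(\x,U^i)=0,\qquad U^i(T,\cdot)=G^i_N.
\end{equation}
This is a semilinear heat system. Its nonlinearity is locally Lipschitz from $C^1_b$ to $C_b$ with linear growth, and the equations for the higher derivatives are linear in the terms of top order. By Duhamel's formula, it has a unique solution $U_N=(U_N^i)$, whose derivatives of all orders are bounded by constants depending on $N$ and on the data. By uniqueness, $U_N$ is symmetric.

\subsection{Main results}

Throughout, $C$ denotes a constant depending only on $(d,q,K,T,\gamma)$.

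\begin{theorem}\label{th:est}
For all $N\geq2$ and all admissible data, we have $|U_N^i|\leq K(1+T)$ and
\begin{equation}\label{eq:lip}
|U^i_N(t,\x)-U^i_N(t,\x')|\leq C\big(|x_i-x_i'|+W_1(m_\x,m_{\x'})\big),\qquad t\in[0,T],\ \x,\x'\in(\R^d)^N.
\end{equation}
\end{theorem}

We write $\x^N\to\mu$ if $m_{\x^N}\to\mu$ in $\Pc_1$ with bounded second moments.

\begin{theorem}\label{th:fb}
Under Assumption~\ref{hyp}, there is a bounded continuous map $U:[0,T]\times\R^d\times\Pc_1\to\R^q$, Lipschitz in $(x,\mu)$ uniformly in $t$, such that for all $(t,\mu)\in[0,T]\times\Pc_2$:

\smallskip\noindent{\rm(i)} the system~\eqref{eq:fb} has a solution, and all solutions give the same law to $(\xi,m)$;

\smallskip\noindent{\rm(ii)} every solution satisfies $Y_s=U(s,\xi_s,m_s)$, and conversely this formula defines a solution for every controlled population with $\alpha_s=b(\xi_s,U(s,\xi_s,m_s))$;

\smallskip\noindent{\rm(iii)} if admissible data approximate $(b,F,G)$ uniformly as $N\to\infty$, then
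\begin{equation}\label{eq:conv}
U_N^{i_N}(s_N,\x^N)\to U(s,x,\nu)\quad\text{whenever}\quad(s_N,x^N_{i_N},m_{\x^N})\to(s,x,\nu).
\end{equation}
If $\x^N\to\mu$, the empirical measure of~\eqref{eq:sde} under the feedback $b_N(x_k,U_N^k)$ converges in law to $m$.
\end{theorem}

\begin{theorem}\label{th:control}
In the control problem, suppose that $D_\mu f$ and $D_\mu g$ are bounded and Lipschitz. Then:

\smallskip\noindent{\rm(i)} $v_N(t,\cdot)$ is differentiable, and $ND_iv_N$ satisfies~\eqref{eq:lip} with a constant independent of $N$;

\smallskip\noindent{\rm(ii)} $v_N(t,\x^N)\to v(t,\mu)$ whenever $\x^N\to\mu$, and $v(t,\cdot)$ is differentiable at every point of $\Pc_2$, with Lipschitz derivative $D_\mu v=U$;

\smallskip\noindent{\rm(iii)} a controlled population is optimal if and only if $\alpha_s=-U(s,\xi_s,m_s)$, and such a population exists and is unique in law;

\smallskip\noindent{\rm(iv)} for any sequence of controls whose costs exceed $v_N(t,\x^N)$ by $o(1)$, with $\x^N\to\mu$, the finite dimensional distributions of $m_{\X}$ converge to those of the optimal flow $m$.
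\end{theorem}

\begin{theorem}\label{th:game}
In the game, suppose that $D_xf$ and $D_xg$ are bounded and Lipschitz. Then there is at most one equilibrium in law, and every equilibrium satisfies $\alpha_s=-U(s,\xi_s,m_s)$. If $f$ and $g$ are convex in $x$, an equilibrium exists.
\end{theorem}

Some comments are in order. First, these results are due to the noise. Take $\gamma=0$, $d=1$, $T>1$, $f=0$ and an initial law of mean zero, and let $\bar\mu$ denote the mean of $\mu$. For $g(\mu)=\cos\bar\mu$, the control problem reduces to minimizing $\cos z+z^2/(2T)$, which has two minimizers. For $g(x,\mu)=-x\sin\bar\mu$, each of the solutions of $z=T\sin z$ gives an equilibrium, and there are at least three.

Second, the convexity in Theorem~\ref{th:game} only serves to turn a first order condition into optimality. It is also assumed in~\cite{do}, and it places no restriction on the dependence on the measure. Our equilibria are of mean field type: we do not treat games in which a family accounts for its own impact on $m$.

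Finally, our setting differs from that of~\cite{claisse} in that the size of the population is constant and only the movement is controlled. Variable size and controlled reproduction are not covered here.

\section{Some properties of the controlled population}\label{sec:prop}

\subsection{Ancestral lines}

For $r\leq s$, let $a_{r,s}(j)$ be the label at time $r$ of the ancestor of the particle labelled $j$ at time $s$. Let $A_{r,s}$ be the range of $a_{r,s}$. These objects depend only on the increments of $Q$ on $(r,s]$, and
\begin{equation}\label{eq:line}
X^j_s=X_r^{a_{r,s}(j)}+\int_r^s\alpha_u^{a_{u,s}(j)}du+\int_r^sdB_u^{a_{u,s}(j)}.
\end{equation}
Let $\kappa_T$ be a uniform label independent of $(B,Q)$, and set
\[
\kappa_r:=a_{r,T}(\kappa_T),\qquad \xi_r:=X_r^{\kappa_r},\qquad \Fh_r:=\Fc_r\vee\sigma(\kappa_r).
\]
Since $\kappa_r=a_{r,s}(\kappa_s)$, the family $(\Fh_r)$ is a filtration. The pair $(\kappa_r,A_{r,s})$ is independent of $\Fc_r$, and its law is invariant under permutations of the labels. In particular $\kappa_r$ is uniform and independent of $\Fc_r$. Hence, for bounded $\Fc_s$-measurable variables $\psi^j$,
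\begin{equation}\label{eq:many}
\E\big[\psi^{\kappa_s}\mid\Fh_r\big]=\E\Big[\sum_{j:\,a_{r,s}(j)=i}\psi^j\,\Big|\,\Fc_r\Big]\qquad\text{on }\{\kappa_r=i\}.
\end{equation}
When the system starts at time $t$, we write $\P^i:=\P(\cdot\mid\kappa_t=i)$, so that $\P=\frac1N\sum_i\P^i$.

\begin{lemma}\label{lem:anc}
For $r<s$ and nonnegative $\Fc_r$-measurable variables $\psi^k$,
\[
\E\Big[\sum_{k\in A_{r,s}}\psi^k\,\Big|\,\Fh_r\Big]\leq\psi^{\kappa_r}+\frac{4}{\gamma(s-r)}\,\frac1N\sum_k\psi^k.
\]
In particular, $\E\sum_{k\in A_{r,s}}\psi^k\leq C(s-r)^{-1}\E\psi^{\kappa_r}$.
\end{lemma}

\begin{proof}
Backward in time, the number of ancestors jumps from $n$ to $n-1$ at rate $\gamma n(n-1)/2$. By Jensen's inequality, $n(u):=\E|A_{s-u,s}|$ satisfies $n'\leq-\frac\gamma2(n-1)^2$, whence $n(u)-1\leq2/(\gamma u)$. The set $A_{r,s}$ contains $\kappa_r$. By permutation invariance, given $\Fh_r$, it contains each other label with probability $(n(s-r)-1)/(N-1)$.
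\end{proof}

\subsection{Semimartingale decomposition}

\begin{lemma}\label{lem:ito}
Let $\X$ solve~\eqref{eq:sde} for some control $\alpha$, and let $\Phi$ be a symmetric family of class $C^{1,2}_b$. Set $\Lc^i_r:=\partial_r+\frac12\Delta+\Rc^i+\sum_k\alpha^k_r\cdot D_k$. Then
\[
\Phi^{\kappa_s}(s,\X_s)-\int_t^s\Lc_r^{\kappa_r}\Phi^{\kappa_r}(r,\X_r)\,dr
\]
is an $(\Fh_s)$-martingale under $\P$ and under each $\P^i$.
\end{lemma}

\begin{proof}
Fix a particle at time $r$, and let $V_s$ be the set of its descendants at time $s\geq r$. Consider $S_s=\sum_{i\in V_s}\Phi^i(s,\X_s)$. A jump of $Q^{kj}$ removes $j$ from $V$, and then adds it if $k\in V$. By symmetry, $\Phi^j(\x^{kj})=\Phi^k(\x^{kj})$. The value of $S$ after the jump is therefore
\[
\sum_{i\in V}\big(\1_{j\neq i}+\1_{k=i}\big)\Phi^i(\x^{kj}).
\]
For each $i$, these weights sum to $N(N-1)$ over the pairs $k\neq j$. By It\^o's formula, the $(\Fc_s)$-drift of $S$ is $\sum_{i\in V_s}\Lc^i_s\Phi^i(s,\X_s)$. We conclude by~\eqref{eq:many}.
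\end{proof}

\subsection{Shifts of the Brownian motions}

Let $\Hc_r:=\Fc_r\vee\sigma(Q,\kappa_T)$ be the filtration in which the whole genealogy is known from the start. Under $\P$ and each $\P^i$, the process $B$ is an $(\Hc_r)$-Brownian motion. A \emph{shift} is a bounded $(\Hc_r)$-progressive process $w=(w^1,\dots,w^N)$. Its cost is
\[
I(w):=\E\int\sum_k|w^k_r|^2\,dr.
\]

\begin{lemma}\label{lem:shift}
Let $\Xi$ be a measurable function of $(B,Q,\kappa_T)$ with values in $[0,c]$, and let $\Xi^w$ be the same function of $(B+\int w\,dr,Q,\kappa_T)$. Then, for all $\lambda>0$,
\[
|\E\Xi^w-\E\Xi|\leq c\sqrt{I(w)},\qquad \E\Xi^w\leq\frac{I(w)}\lambda+e^{c\lambda}\,\E\Xi.
\]
The same holds with $\P^i$ in place of $\P$.
\end{lemma}

\begin{proof}
By Girsanov's theorem, there is a measure $\P'$ under which $(B+\int w\,dr,Q,\kappa_T)$ has the original law of $(B,Q,\kappa_T)$, and the entropy of $\P$ relative to $\P'$ is $I(w)/2$. The first bound is Pinsker's inequality. The second follows from the entropy inequality
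\[
\lambda\E\Xi^w\leq\tfrac12I(w)+\log\E e^{\lambda\Xi}\leq\tfrac12I(w)+\lambda e^{c\lambda}\E\Xi.\qedhere
\]
\end{proof}

\section{The uniform estimate}\label{sec:est}

We now prove Theorem~\ref{th:est}. We drop the index $N$ and write
\[
b^k(t,\x):=b(x_k,U^k(t,\x)),\qquad \hat F^k(t,\x):=F^k(\x,U^k(t,\x)).
\]
Given $(t,\x)$, let $\X$ be the strong solution of~\eqref{eq:sde} with $\alpha^k_s=b^k(s,\X_s)$. Set
\[
Y_s:=U^{\kappa_s}(s,\X_s),\qquad M_s:=Y_s+\int_t^s\hat F^{\kappa_r}(r,\X_r)\,dr.
\]
By Lemma~\ref{lem:ito} and~\eqref{eq:pde}, $M$ is an $(\Fh_s)$-martingale. In particular $U^i(t,\x)=\E^iM_T$, so that $|U^i|\leq K(1+T)$. We define the energies
\[
\Ec^i(h):=\E^i|M_{t+h}-M_t|^2,\qquad \Ec(h):=\frac1N\sum_i\Ec^i(h)=\E|M_{t+h}-M_t|^2.
\]
They depend on $(t,\x)$, are nondecreasing in $h$ and are bounded by $C$.

\subsection{Decay of the energy}

\begin{proposition}\label{prop:energy}
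Let $h_0\in(0,T]$. Then $\Ec(h)\to0$ as $h\to0$, uniformly in $t\leq T-h_0$, in $\x$, in $N$ and in the admissible data.
\end{proposition}

\begin{proof}
We shift time so that $t=0$. Let $0<s\leq\tau/2$ and $\tau\leq h_0\wedge1$, and put
\[
\omega:=\Ec(\tau)-\Ec(s)+\tau,\qquad c:=2K(1+T).
\]
We claim that, for all $\lambda>0$,
\begin{equation}\label{eq:claim}
\Ec(s)\leq C\Big(\frac1\lambda+e^{c\lambda}\sqrt\omega+\frac{\sqrt s}\tau\Big).
\end{equation}
Let $\X^0$ and $\X^1$ be the states at time $\tau$ of the system~\eqref{eq:sde} with zero control, started at time $s$ from $\X_s$ and from $\X_s+(\tau-s)\alpha_s$ respectively. Define
\[
\psi(\x'):=|U^{\kappa_\tau}(\tau,\x')-Y_s|\in[0,c].
\]
We will apply Lemma~\ref{lem:shift} twice to $\Xi=\psi(\X^1)$. Both shifts vanish before time $s$, so they leave $\X_s$, $\alpha_s$ and $Y_s$ unchanged.

\smallskip\noindent\textsl{First step.} Set $\rho(r):=\max(s,2r-\tau)$ for $r\in[s,\tau)$, so that $0\leq r-\rho(r)\leq\tau-r$. For any bounded measurable function $\varphi$, a change of variable gives
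\[
\int_s^\tau2\big(\varphi(r)-\varphi(\rho(r))\big)dr=\int_s^\tau\varphi(r)\,dr-(\tau-s)\varphi(s).
\]
Apply this to the drift along each ancestral line. In view of~\eqref{eq:line}, the shift
\[
w^k_r:=2\Big(\alpha^k_r-\alpha_{\rho(r)}^{a_{\rho(r),r}(k)}\Big)\1_{k\in A_{r,\tau}},\qquad s\leq r<\tau,
\]
turns $\X^1$ exactly into $\X_\tau$.

Let us estimate its cost. We have $\alpha_r^{\kappa_r}=b(\xi_r,Y_r)$ and, by~\eqref{eq:line}, $\E|\xi_r-\xi_{r'}|^2\leq C|r-r'|$. Since $M$ has orthogonal increments,
\[
\E\big|\alpha_r^{\kappa_r}-\alpha_{\rho(r)}^{\kappa_{\rho(r)}}\big|^2\leq C\big(\Ec(r)-\Ec(\rho(r))+\tau-r\big).
\]
Moreover, by Fubini's theorem,
\[
\int_s^\tau\frac{\Ec(r)-\Ec(\rho(r))}{\tau-r}\,dr=\int_{(s,\tau)}d\Ec(u)\int_u^{(u+\tau)/2}\frac{dr}{\tau-r}\leq(\log2)\big(\Ec(\tau)-\Ec(s)\big).
\]
Lemma~\ref{lem:anc} thus yields $I(w)\leq C\omega$. As $\E\psi(\X_\tau)=\E|Y_\tau-Y_s|\leq C\sqrt\omega$, the first bound of Lemma~\ref{lem:shift} gives $\E\psi(\X^1)\leq C\sqrt\omega$.

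\smallskip\noindent\textsl{Second step.} The shift
\[
w^k_r:=-2\alpha_s^{a_{s,r}(k)}\1_{k\in A_{r,\tau}},\qquad s\leq r\leq\frac{s+\tau}2,
\]
turns $\X^1$ into $\X^0$, and its cost is at most $C$ by Lemma~\ref{lem:anc}. The second bound of Lemma~\ref{lem:shift} gives $\E\psi(\X^0)\leq C(\lambda^{-1}+e^{c\lambda}\sqrt\omega)$.

Let $\Phi$ be the smooth symmetric solution of the linear system
\[
\big(\partial_r+\tfrac12\Delta+\Rc^i\big)\Phi^i=0,\qquad\Phi^i(\tau,\cdot)=U^i(\tau,\cdot),
\]
and write $\Phi_r:=\Phi^{\kappa_r}(r,\X_r)$. By Lemma~\ref{lem:ito}, $\Phi_s=\E[U^{\kappa_\tau}(\tau,\X^0)\mid\Fh_s]$. Therefore
\begin{equation}\label{eq:step2}
\E|Y_s-\Phi_s|\leq C\big(\lambda^{-1}+e^{c\lambda}\sqrt\omega\big).
\end{equation}

\smallskip\noindent\textsl{Third step.} For $r\leq\tau/2$, $j\neq i$ and all $\x'$, $\z$, we have
\begin{equation}\label{eq:smooth}
|D_\z\Phi^i(r,\x')|\leq\frac C\tau|\z|_\infty,\qquad|\Phi^i(r,(\x')^{kj})-\Phi^i(r,\x')|\leq\frac C{N\tau}.
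\end{equation}
Indeed, $\Phi^i(r,\x')$ is the expectation of $U^{\kappa_\tau}(\tau,\cdot)$, given $\kappa_r=i$, for the uncontrolled system started from $(r,\x')$. Replacing $\x'$ by $\x'+\z$ has the same effect at time $\tau$ as the shift $w^k_u=\frac2{\tau-r}z_{a_{r,u}(k)}\1_{k\in A_{u,\tau}}$ on the first half of $[r,\tau]$. Its cost is at most $C|\z|_\infty^2/\tau^2$, and the first bound follows from Lemma~\ref{lem:shift}. Changing $x'_j$ has no effect at time $\tau$ unless $j\in A_{r,\tau}$. By Lemma~\ref{lem:anc}, this event has conditional probability at most $C/(N\tau)$, which gives the second bound.

The first bound in~\eqref{eq:smooth} implies $\sum_k|D_k\Phi^i|\leq C/\tau$. Hence, on $[0,\tau/2]$, the drift of $\Phi_r$ is bounded by $C/\tau$, and
\[
\sum_k|D_k\Phi^i|^2+\frac\gamma2\sum_{k\neq j}\big(\1_{j\neq i}+\1_{k=i}\big)\big|\Phi^i(r,(\x')^{kj})-\Phi^i(r,\x')\big|^2\leq\frac C{\tau^2}.
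\]
Applying Lemma~\ref{lem:ito} to $\Phi$ and $|\Phi|^2$, we obtain $\E|\Phi_s-\Phi_0|^2\leq Cs/\tau^2$.

Now $M_0$ is the orthogonal projection of $M_s$ on $L^2(\Fh_0)$, and $\Phi_0$ is $\Fh_0$-measurable. All these variables being bounded,
\[
\Ec(s)\leq\E|M_s-\Phi_0|^2\leq C\big(s+\E|Y_s-\Phi_s|+\E|\Phi_s-\Phi_0|\big).
\]
Together with~\eqref{eq:step2}, this proves~\eqref{eq:claim}.

\smallskip\noindent\textsl{Fourth step.} Let $n\geq\max(2,1/h_0)$ be an integer, $\tau_0:=1/n$ and $\tau_{k+1}:=\tau_k^3$. Since $\Ec$ is nondecreasing and bounded, there is $k<n$ with $\Ec(\tau_k)-\Ec(\tau_{k+1})\leq C/n$. Apply~\eqref{eq:claim} with $\tau=\tau_k$, $s=\tau_{k+1}$ and $\lambda=(\log n)/(4c)$. We get $\Ec(\tau_n)\leq\Ec(\tau_{k+1})\leq C/\log n$, and $\tau_n$ depends only on $n$.
\end{proof}

\subsection{Gradient bound}

Define
\[
\ell^i(t,\x):=1+\sup_{|\z|_\infty\leq1}|D_\z U^i(t,\x)|,\qquad L:=\sup_{t,\x,i}\ell^i,\qquad\bar L:=\sup_{t,\x}\Big(\frac1N\sum_i(\ell^i)^2\Big)^{1/2}.
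\]
Then $1\leq\bar L\leq L<\infty$, and
\begin{equation}\label{eq:coef}
|D_\z b^k|\leq K\ell^k|\z|_\infty,\qquad|D_\z\hat F^k|\leq2K\ell^k|\z|_\infty.
\end{equation}

We first look near the terminal time. Let $L(t)$ be the supremum of the $\ell^i$ over $[t,T]$, which is continuous in $t$. Births do not increase the distance $|\cdot|_\infty$ between two solutions driven by the same noise. By Gr\"onwall's lemma and the formula $U^i(t,\x)=\E^iM_T$,
\[
L(t)\leq1+2K\big(1+L(t)(T-t)\big)e^{KL(t)(T-t)}.
\]
By continuity, there is $h_0\in(0,T]$, depending only on $K$ and $T$, such that
\begin{equation}\label{eq:short}
L(T-h_0)\leq2+2K.
\end{equation}
We keep this $h_0$ from now on.

\begin{lemma}\label{lem:bismut}
Let $\Lambda\geq1$ and $\delta\in(0,1/2)$, and suppose that $h:=\Lambda/L\leq h_0$. For $t\leq T-h_0$,
\begin{equation}\label{eq:bismut}
\ell^i(t,\x)\leq C_\Lambda\big(\delta L+\sqrt L\big)+\sqrt{\Ec^i(h)}\,\Big(\frac{CL}\Lambda+C_\Lambda\bar L\sqrt{\log(1/\delta)}\Big),
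\end{equation}
where $C_\Lambda$ depends only on $\Lambda$ and $(d,q,K,T,\gamma)$.
\end{lemma}

\begin{proof}
Take $t=0$ again, and let $|\z|_\infty\leq1$. We perturb the initial condition in the direction $\z$ and shift the noise so as to cancel most of the perturbation at time $h$. Define $\eta$ by $\eta_0=\z$ and the following linear dynamics. At a jump of $Q^{kj}$, $\eta^j$ is replaced by $\eta^k$. Between jumps,
\[
\dot\eta^k_r=D_{\eta_r}b^k(r,\X_r)-w^k_r,
\]
where
\[
w^k_r:=\Big(D_{\eta_r}b^k(r,\X_r)+\frac2h\,z_{a_{0,r}(k)}\1_{r\leq h/2}\Big)\1_{k\in A_{r,h}}\1_{r\leq(1-\delta)h}.
\]
For $k\in A_{r,h}$ and $r\leq(1-\delta)h$, we have $\eta^k_r=(1-2r/h)^+z_{a_{0,r}(k)}$. For all other $(k,r)$, we have $|\dot\eta^k_r|\leq KL|\eta_r|_\infty$. By Gr\"onwall's lemma, $|\eta_r|_\infty\leq e^{K\Lambda}$ on $[0,h]$, so that $w$ is a shift. Since $\eta$ vanishes on $A_{(1-\delta)h,h}$ at time $(1-\delta)h$, we also get
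\[
|\eta_h|_\infty\leq\delta K\Lambda e^{K\Lambda}.
\]

Let $\X^\eps$ be the solution with feedback $(b^k)$, started from $\x+\eps\z$ and driven by $B-\eps\int w\,dr$. Let $M^\eps$ be defined from $\X^\eps$ as $M$ is from $\X$. As the $b^k$ have bounded second derivatives, $\X^\eps=\X+\eps\eta+O(\eps^2)$ on $[0,h]$, uniformly on the probability space for fixed $N$ and fixed data. With $S:=\sum_k\int_0^hw^k_r\cdot dB^k_r$, Girsanov's theorem gives
\[
U^i(0,\x+\eps\z)=\E^i\Big[M^\eps_h\exp\Big(\eps S-\frac{\eps^2}2\langle S\rangle\Big)\Big].
\]
We differentiate at $\eps=0$ and use $\E^iS=0$:
\[
D_\z U^i(0,\x)=\E^i\Big[D_{\eta_h}U^{\kappa_h}(h,\X_h)+\int_0^hD_{\eta_r}\hat F^{\kappa_r}(r,\X_r)\,dr\Big]+\E^i\big[(M_h-M_0)S\big].
\]
The first expectation is bounded by $C_\Lambda(\delta L+1)$. For the second, \eqref{eq:coef} and Lemma~\ref{lem:anc} yield
\begin{align*}
\E^iS^2&\leq\frac8{h^2}\int_0^{h/2}\E^i|A_{r,h}|\,dr+C_\Lambda\int_0^{(1-\delta)h}\E^i\sum_{k\in A_{r,h}}\ell^k(r,\X_r)^2\,dr\\
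&\leq\frac C{h^2}+C_\Lambda\big(L^2h+\bar L^2\log(1/\delta)\big).
\end{align*}
We conclude by the Cauchy--Schwarz inequality, using $h=\Lambda/L$ and $\Ec^i\leq C$.
\end{proof}

\begin{proposition}\label{prop:grad}
We have $L\leq C$.
\end{proposition}

\begin{proof}
Otherwise there is a sequence of sizes $N$ and admissible data, with the same $(d,q,K,T,\gamma)$, along which $L\to\infty$. We use~\eqref{eq:bismut} twice. The times $t\geq T-h_0$ are covered by~\eqref{eq:short}.

First take $\Lambda=1$ and the quadratic mean of~\eqref{eq:bismut} over $i$. Since $\bar L\leq L$,
\[
\frac{\bar L}L\leq C\delta+C\big(1+\sqrt{\log(1/\delta)}\big)\sup_{t\leq T-h_0,\,\x}\sqrt{\Ec(1/L)}+o(1).
\]
By Proposition~\ref{prop:energy}, and as $\delta$ is arbitrary, $\bar L/L\to0$.

Next take any $\Lambda$ and the supremum of~\eqref{eq:bismut} over $(t,\x,i)$, using only $\Ec^i\leq C$. Dividing by $L$ and passing to the limit, we obtain $1\leq C_\Lambda\delta+C/\Lambda$. This is false if we choose $\Lambda$ large and then $\delta$ small.
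\end{proof}

\subsection{Influence of a single particle}

\begin{proof}[Proof of Theorem~\ref{th:est}]
Let $L_1(t):=N\sup_\x\max_{j\neq i}|D_jU^i(t,\x)|$, so that $|D_\z U^k|\leq L|z_k|+L_1|\z|_1$. We show that $L_1\leq C$.

Fix $j\neq i$ and $\z$ with $|z_j|=1$ and $z_k=0$ for $k\neq j$. Set $\zeta^k_r:=z_{a_{t,r}(k)}$. The process $\X+\eps\zeta$ solves~\eqref{eq:sde} from $\x+\eps\z$ with the same control $\alpha$ as $\X$. Apply Lemma~\ref{lem:ito} to this process and to $U$, use~\eqref{eq:pde}, and differentiate at $\eps=0$:
\[
D_\z U^i(t,\x)=\E^i\Big[D_{\zeta_T}G^{\kappa_T}(\X_T)+\int_t^T\Big(D_{\zeta_r}\hat F^{\kappa_r}+\sum_kD_{\zeta_r}b^k\cdot D_kU^{\kappa_r}\Big)(r,\X_r)\,dr\Big].
\]
Under $\P^i$ we have $\zeta_r^{\kappa_r}=0$. By Proposition~\ref{prop:grad}, we can write $D_{\zeta_r}b^k=z'_k+z''_k$ with $|z'_k|\leq C|\zeta^k_r|$ and $|z''_k|\leq KL_1(r)|\zeta_r|_1$. The sum over $k$ is then bounded by
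\[
L_1(r)|\z'|_1+L|\z''|_\infty\leq CL_1(r)|\zeta_r|_1.
\]
Hence
\[
|D_\z U^i(t,\x)|\leq K\E^i|\zeta_T|_1+C\int_t^T(1+L_1(r))\,\E^i|\zeta_r|_1\,dr.
\]
Now $N|\zeta_r|_1$ is the number of descendants of $j$. Under $\P^i$, the sizes of the $N-1$ families other than that of $i$ have the same law, and their sum is at most $N-1$. Thus $\E^i|\zeta_r|_1\leq1/N$, and Gr\"onwall's lemma gives $L_1\leq C$. We have proved that
\begin{equation}\label{eq:deriv}
|D_iU^i|\leq C,\qquad|D_jU^i|\leq C/N\quad\text{for }j\neq i.
\end{equation}
Finally, $U^i$ is invariant under permutations of the labels other than $i$. By Kantorovich duality, an optimal such permutation gives $\frac1N\sum_{j\neq i}|x_j-x'_j|\leq W_1(m_\x,m_{\x'})+|x_i-x_i'|/N$. This yields~\eqref{eq:lip}.
\end{proof}

\section{Proof of Theorem~\ref{th:fb}}\label{sec:lim}

Fix a sequence of admissible data approximating $(b,F,G)$ uniformly. Let $\X^N$ be the corresponding system of Section~\ref{sec:est}, and set $m^N_s:=m_{\X^N_s}$ and $\xi^N_s:=X_s^{N,\kappa_s}$. These processes are taken constant before their initial time.

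\subsection{Approximation procedure}

\paragraph{Compactness.} The symmetric family $\Phi^i(\x)=1+|x_i|^2+m_\x(|\cdot|^2)$ satisfies $\Lc^i\Phi^i\leq C\Phi^i$, because $\Rc^i[m_\x(\varphi)]=\gamma(\varphi(x_i)-m_\x(\varphi))$. By Lemma~\ref{lem:ito} and localization, $e^{-Cs}\Phi^{\kappa_s}(\X^N_s)$ is a supermartingale. Sets of measures with bounded second moments are compact in $\Pc_1$, so we have compact containment. For $\varphi\in C^2_b$, the same lemma shows that the drift of $m^N_s(\varphi)$ and the density of its bracket are bounded uniformly in $N$. Its jumps are $O(1/N)$. Also, $\xi^N$ is a Brownian motion with a bounded drift.

By the criteria of Aldous and Jakubowski (see~\cite[Ch.~3]{dawson}), the laws of $(\xi^N,m^N)$ under $\P^{i_N}$ are tight, with continuous limit points. This holds for any initial data $(t_N,\x^N,i_N)$ such that $\Phi^{i_N}(\x^N)$ is bounded. It follows that it also holds under $\P$ when $\x^N\to\mu$.

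By Theorem~\ref{th:est} and the martingale property of $M$,
\[
|U_N^i(t,\x)-U_N^i(t+h,\x)|\leq Kh+C\,\E^i\Big[1\wedge\big(|\xi^N_{t+h}-x_i|+W_1(m^N_{t+h},m_\x)\big)\Big].
\]
The right-hand side vanishes as $N\to\infty$ and then $h\to0$, uniformly in $t$ and on the sets $\{\Phi^i(\x)\leq R\}$. We combine this with~\eqref{eq:lip}, the Arzel\`a--Ascoli theorem and a diagonal argument. Every subsequence then has a further subsequence along which~\eqref{eq:conv} holds, for some bounded continuous $U$ which is Lipschitz in $(x,\mu)$. The bound~\eqref{eq:lip} allows us to pass from measures with bounded second moments to all of $\Pc_1$. We work along such a subsequence.

\paragraph{Existence.} Let $\x^N\to\mu$, and let $(\xi,m)$ be a limit point of $(\xi^N,m^N)$ under $\P$. Let $(\Fc_s)$ be its augmented filtration and $(\Gc_s)$ the natural filtration of $m$. Put
\[
\beta_s(x):=b(x,U(s,x,m_s)),\qquad\alpha_s:=\beta_s(\xi_s),\qquad Y_s:=U(s,\xi_s,m_s).
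\]
In the particle system, $\kappa_s$ is uniform and independent of the past of $m^N$. Thus $m^N_s$ is the conditional law of $\xi^N_s$ given this past. This passes to the limit and gives Definition~\ref{def:pop}(i).

Given $\phi$ on $(\R^d)^n$, let $\Phi^i(\x)$ be the average of $\phi(x_i,x_{j_2},\dots,x_{j_n})$ over distinct labels $j_2,\dots,j_n$ different from $i$. This family is symmetric and differs from $\langle\phi\rangle(x_i,m_\x)$ by $O(1/N)$. Moreover, $\Rc^i\Phi^i$ is the same average of $\Rc^1\phi$. Indeed, the terms in which a sampled particle is replaced by an unsampled one cancel upon exchanging the two labels.

Apply Lemma~\ref{lem:ito} to $\Phi$. All the terms are bounded, and they converge by~\eqref{eq:conv} and Skorokhod's representation. This gives Definition~\ref{def:pop}(ii). In the same way, $Y_s+\int_t^sF(\xi_r,m_r,Y_r)dr$ is a martingale, and $Y_T=G(\xi_T,m_T)$. Hence~\eqref{eq:fb} has a solution.

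\subsection{Uniqueness}

\begin{lemma}\label{lem:comp}
Consider any controlled population, and set $U_s:=U(s,\xi_s,m_s)$. Then
\[
\E\Big|U_s-\E\Big[G(\xi_T,m_T)+\int_s^TF(\xi_r,m_r,U_r)\,dr\,\Big|\,\Fc_s\Big]\Big|\leq C\int_s^T\E|\alpha_r-b(\xi_r,U_r)|\,dr.
\]
\end{lemma}

\begin{proof}
Apply Definition~\ref{def:pop}(ii) with $n=N$ and $\phi=U^1_N$. By~\eqref{eq:pde}, the integrand is $-\langle\hat F^1_N\rangle$ plus the error
\[
\Big\langle(\alpha_r-b^1_N)\cdot D_1U^1_N+\sum_{k\geq2}(\beta_r(x_k)-b_N^k)\cdot D_kU^1_N\Big\rangle(\xi_r,m_r).
\]
By~\eqref{eq:deriv} and symmetry, this error is at most $C\langle|\alpha_r-b^1_N|+|\beta_r(x_2)-b^2_N|\rangle$. By the law of large numbers and~\eqref{eq:conv}, this bound converges to
\[
C\Big(|\alpha_r-b(\xi_r,U_r)|+\int|\beta_r(x)-b(x,U(r,x,m_r))|\,m_r(dx)\Big).
\]
Likewise $\langle U^1_N\rangle\to U_r$ and $\langle\hat F^1_N\rangle\to F(\xi_r,m_r,U_r)$. By Definition~\ref{def:pop}(i) and Jensen's inequality, the last integral has expectation
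\[
\E|\beta_r(\xi_r)-b(\xi_r,U_r)|\leq\E|\alpha_r-b(\xi_r,U_r)|.
\]
We conclude by dominated convergence.
\end{proof}

For a solution of~\eqref{eq:fb}, the lemma gives $\E|Y_s-U_s|\leq C\int_s^T\E|Y_r-U_r|dr$. Hence $Y_s=U_s$. Conversely, if $\alpha_s=b(\xi_s,U_s)$, the lemma says that $Y_s=U_s$ solves~\eqref{eq:fb}. This proves (ii).

The identity $Y_t=U(t,\xi_t,\mu)$ holds for every limit point $U$ of every approximating sequence. Two such limit points therefore agree at $(t,x,\mu)$ for $\mu$-almost every $x$. Since they are continuous and measures of full support in $\Pc_2$ are dense in $\Pc_1$, they coincide. Thus~\eqref{eq:conv} holds along the whole sequence.

Finally, let $s_1\in(t,T]$ and let $\Psi:\R^d\times\Pc_1\to\R$ be bounded and Lipschitz. Consider the system with horizon $s_1$, backward dimension $q+1$, source $(F,0)$ and terminal condition $(U(s_1,\cdot),\Psi)$, where $b$ and $F$ ignore the last coordinate. It satisfies Assumption~\ref{hyp} with a larger $K$. Any solution of~\eqref{eq:fb}, completed by the process $\E[\Psi(\xi_{s_1},m_{s_1})\mid\Fc_s]$, solves this system. By (ii),
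\[
\E[\Psi(\xi_{s_1},m_{s_1})\mid\Fc_s]=\tilde\Psi(s,\xi_s,m_s),\qquad t\leq s\leq s_1,
\]
where $\tilde\Psi(s,\cdot)$ is bounded, Lipschitz and independent of the solution. The law of $(\xi_t,m_t)$ is prescribed. Backward induction therefore determines all the finite dimensional distributions of $(\xi,m)$. This proves (i). It also shows that $(\xi^N,m^N)$ has a single limit point, which completes (iii).\qed

\section{Optimal control and games}\label{sec:app}

Let $K$ bound $F$, $G$ and their Lipschitz constants, and set $R:=K(1+T)$. Choose $H\in C^\infty_c(\R^d)$ such that $H(y)=|y|^2/2$ for $|y|\leq R$, and let $b:=-DH$. The bounds $|U^i_N|\leq R$ and $|Y|\leq R$ do not involve $b$. Hence $b(y)=-y$ at all the points where it is evaluated below.

\begin{proof}[Proof of Theorem~\ref{th:control}]
Let $f_N$ and $g_N$ be mollifications of $f(m_\x)$ and $g(m_\x)$ at a scale tending to zero. Then $b$, $F^i_N:=ND_if_N$ and $G^i_N:=ND_ig_N$ are admissible data, for a larger constant. Let $V_N$ be the smooth solution of the HJB equation
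\begin{equation}\label{eq:hjb}
\partial_tV_N+\frac12\Delta V_N+\Rc V_N-\frac1N\sum_kH(ND_kV_N)+f_N=0,\qquad V_N(T,\cdot)=g_N.
\end{equation}
It is invariant under permutations, so that
\[
D_i\big[V_N(\x^{kj})\big]=\big(\1_{j\neq i}+\1_{k=i}\big)(D_iV_N)(\x^{kj}).
\]
This gives $D_i\Rc V_N=\Rc^iD_iV_N$. Differentiating~\eqref{eq:hjb}, we find that $U^i_N=ND_iV_N$ solves~\eqref{eq:pde}. By It\^o's formula, the cost of a control $\alpha$, computed with $f_N$ and $g_N$, equals
\begin{equation}\label{eq:verifN}
V_N(t,\x)+\E\int_t^T\frac1{2N}\sum_k|\alpha^k_s+U^k_N(s,\X_s)|^2ds.
\end{equation}
Thus $V_N$ is the value function of the mollified problem, and $\|V_N-v_N\|_\infty$ vanishes with the scale of mollification. Letting this scale go to zero for fixed $N$ in Theorem~\ref{th:est} proves (i).

Now take any controlled population, with cost $J$. Apply Definition~\ref{def:pop}(ii) to $\phi=V_N$ and take expectations. By Definition~\ref{def:pop}(i), the variable $\xi_r$ may be integrated against $m_r$. By permutation invariance, $\Rc^1V_N$ and $\Rc V_N$ have the same integral against $m_r^{\otimes N}$, and each of the $N$ drift terms has expectation $N^{-1}\E[\alpha_r\cdot\langle U^1_N\rangle]$. Using~\eqref{eq:hjb}, we get
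\[
\E\Big[\langle g_N\rangle+\int_t^T\langle f_N\rangle\,dr\Big]=\int V_N(t,\cdot)\,d\mu^{\otimes N}+\E\int_t^T\Big(\alpha_r\cdot\langle U^1_N\rangle+\frac12\big\langle|U^1_N|^2\big\rangle\Big)dr.
\]
Let $N\to\infty$ and add $\frac12\E\int_t^T|\alpha_r|^2dr$ to both sides:
\[
J=\lim_{N\to\infty}\int V_N(t,\cdot)\,d\mu^{\otimes N}+\frac12\,\E\int_t^T|\alpha_r+U(r,\xi_r,m_r)|^2dr.
\]
By Theorem~\ref{th:fb}, a controlled population for which the last term vanishes exists and is unique in law. This proves (iii), and shows that the limit above is $v(t,\mu)$.

Since $|U^i_N|\leq R$, the function $V_N$ is $R$-Lipschitz for $W_1$. Hence $V_N(t,\x^N)\to v(t,\mu)$ whenever $\x^N\to\mu$. By~\eqref{eq:deriv},
\[
\Big|V_N(t,\x+\z)-V_N(t,\x)-\frac1N\sum_iU^i_N(t,\x)\cdot z_i\Big|\leq\frac CN\sum_i|z_i|^2.
\]
Take for $(x_i,z_i)$ independent copies of a square integrable pair $(X,Z)$, with $X$ of law $\mu$ and $X+Z$ of law $\nu$. In the limit,
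\[
\big|v(t,\nu)-v(t,\mu)-\E[U(t,X,\mu)\cdot Z]\big|\leq C\,\E|Z|^2.
\]
This proves (ii).

For (iv), let $\X'$ be the system under the given control, and $\X$ the system under the feedback $-U_N$, with the same noise. The integral term in~\eqref{eq:verifN}, evaluated along $\X'$, tends to zero. Births do not change $|\X'_s-\X_s|_1$ on average. By~\eqref{eq:lip},
\[
\E|\X'_s-\X_s|_1\leq C\int_t^s\E|\X'_r-\X_r|_1\,dr+o(1).
\]
We conclude by Gr\"onwall's lemma and Theorem~\ref{th:fb}(iii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:game}]
Given a controlled population, set
\[
Y_s:=\E\Big[D_xg(\xi_T,m_T)+\int_s^TD_xf(\xi_r,m_r)\,dr\,\Big|\,\Fc_s\Big].
\]
By Fubini's theorem, the derivative of~\eqref{eq:game} at $0$ in the direction $\theta$ is $\E\int_t^T\theta_s\cdot(\alpha_s+Y_s)\,ds$. At an equilibrium it vanishes for every $\theta$. Thus $\alpha=-Y$, and the population solves~\eqref{eq:fb}. Theorem~\ref{th:fb} gives uniqueness in law and the form of $\alpha$.

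If $f$ and $g$ are convex in $x$, then~\eqref{eq:game} is convex in $\theta$. Its derivative at $0$ vanishes for the solution of~\eqref{eq:fb}, which is therefore an equilibrium.
\end{proof}

\end{document}
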